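\documentclass{article}

\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{sectsty}
\sectionfont{\centering}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PN}{\mathbb{P}_N}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\we}{\mathbf{e}}
\newcommand{\pp}{\mathfrak{p}}

\title{\large LINEAR INDEPENDENCE OF MODULAR SYMBOLS AND A UNIFORM BOUND FOR THE TORSION OF ELLIPTIC CURVES \normalsize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
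\noindent We prove that the modular symbols of denominator at most $c\sqrt{N}$ are part of a basis of the integral relative homology of $X_0(N)$, and that this range is optimal up to the constant for every $N$. In particular the first $c\sqrt{N}$ Hecke translates of the winding element are linearly independent in every characteristic, where the earlier range was $cN^{1/6}$ for prime powers $N$. We deduce that an elliptic curve over a number field of degree $d$ has at most $2^{d}d^{3+o(1)}$ rational torsion points, and that for large $d$ Oesterl\'e's bound $(3^{d/2}+1)^2$ for torsion primes may be replaced by $(2^{d/2}+1)^2$.
\end{abstract}
\tableofcontents
\pagebreak

\section{Introduction}
\subsection{Motivation}

Modular symbols generate the homology of $X_0(N)$ and compute the central $L$-values of weight two cusp forms and of their twists. Linear independence statements for them are therefore non-vanishing statements, and they have strong Diophantine consequences. The best known is Merel's theorem \cite{Merel} that the torsion of elliptic curves over number fields of degree $d$ is bounded in terms of $d$. Its proof builds on the work of Mazur \cite{Mazur} and Kamienny \cite{Kamienny}, and its central step is the independence of the translates $T_1\we,\dots,T_D\we$ of the winding element $\we=\{0,\infty\}$ when $N$ is large in terms of $D$. \bigbreak

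Two methods have been used for this step. The first is combinatorial, and looks for cycles that meet one of the translates and miss the earlier ones. In this way Merel obtained independence over $\Q$ for primes $N$ with $N/(\log N)^4\gg D^8$. Oesterl\'e (see the appendix to \cite{DKSS}) and Parent \cite{Parent1} lowered the exponent and worked in positive characteristic; Parent's result is independence over every field for prime powers $N\gg D^6$. The second method is analytic, and rests on the Petersson formula. With it VanderKam \cite{VanderKam} reached primes $N\gg_\epsilon D^{2+\epsilon}$, see also \cite{BM} for higher weights. His result holds over $\Q$, whereas the bounds of Oesterl\'e and Parent need independence modulo a small prime. Over function fields Armana \cite{Armana} obtained the exponent $1/2$ by exhibiting a free family of individual symbols of small degree. \bigbreak

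Our first purpose is to determine, up to an absolute constant and for every level, how far the individual symbols $\{r,\infty\}$ remain independent over $\Z$. The answer is that the denominator of $r$ may grow as far as $\sqrt N$ and no further. This extends VanderKam's range to all characteristics and all levels, without the $\epsilon$. The proof follows the combinatorial method, but we do not construct the cycles by hand. We deduce their existence from Selberg's bound for the first Laplace eigenvalue, in the spirit of Abramovich's bound for the gonality of modular curves \cite{Abramovich}.

Our second purpose is to draw the consequences for torsion. Since the level is arbitrary, the order of a torsion point can be treated all at once instead of one prime at a time, and this saves an exponential. We also replace the formal immersion criterion by a computation with $2$-adic logarithms, which lets us reduce modulo $2$ in every degree. \bigbreak

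We do not claim that the exponent $1/2$ is optimal for the Hecke translates, for which the dimension would allow a range linear in $N$. Nor do we approach the polynomial bound for torsion that is expected to hold (see \cite{CP}). All constants below are effectively computable, but we have not computed them.

\subsection{Statement of main results}
The notation is collected in Section \ref{section:notation}. Let
$$H(N)=H_1(X_0(N)(\mathbb{C}),\text{cusps};\Z),$$
a free abelian group of finite rank. We call a finite family in $H(N)$ \emph{primitive} if it can be completed to a $\Z$-basis. Equivalently, the family is linearly independent in $H(N)\otimes F$ for every field $F$.

\begin{theorem}[Symbols of small denominator]\label{thm:symbols}
There is an absolute, effectively computable integer $\kappa\geq 2$ with the following property. For positive integers $N$ and $D$, the family
\begin{equation}\label{eq:family}
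\big(\{r,\infty\}\big)_{r\in\mathcal{F}_D}
\end{equation}
is primitive in $H(N)$ if $N>\kappa^2D^2$, and is linearly dependent if $D\geq 4\sqrt{N}$. Here
\begin{itemize}[itemsep=-0.2em]
\item $\{r,\infty\}$ is the class of the vertical geodesic from $r$ to $\infty$, which depends only on $r$ modulo $1$,
\item $\mathcal{F}_D$ is the set of rational numbers in $[0,1)$ of denominator at most $D$.
\end{itemize}
\end{theorem}

The translates of the winding element are triangular combinations of the symbols \eqref{eq:family}. This gives the first part of the next theorem. The second part restates it in terms of Fourier coefficients, which is the form needed in applications.

\begin{theorem}[Hecke translates]\label{thm:hecke}
Let $N$ and $D$ be positive integers.
\begin{enumerate}[itemsep=0em, label=(\arabic*)]
\item If $N>\kappa^2D^2$, then $T_1\we,\dots,T_D\we$ is a primitive family in $H(N)$.
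\item If $N>\kappa^2\ell_N^2D^2$, then there are $f_1,\dots,f_D\in S_{\we}(N)$ with integer Fourier coefficients such that
\begin{equation}\label{eq:prescribed}
f_j=q^j+O(q^{D+1}).
\end{equation}
\end{enumerate}
Here
\begin{itemize}[itemsep=-0.2em]
\item $\kappa$ is the constant of Theorem \ref{thm:symbols},
\item $\ell_N$ is the least prime that does not divide $N$,
\item $S_{\we}(N)\subseteq S_2(\Gamma_0(N))$ is the span of the forms $g(kz)$, where $g$ is a newform of level $M\mid N$ with $L(g,1)\neq 0$ and $k\mid N/M$.
\end{itemize}
\end{theorem}

\subsection{Torsion of elliptic curves}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Oesterl\'e proved that a prime $p$ dividing $|E(K)_{\text{tors}}|$ satisfies $p\leq(3^{d/2}+1)^2$ (see \cite{DKSS}). Parent \cite{Parent1} proved that a point of order $p^n$ with $p\geq 5$ can exist only if $p^n\leq 65(3^d-1)(2d)^6$, with similar bounds for $p=2,3$. The product of these bounds over all admissible primes is doubly exponential in $d$, and we know of no better published bound for the order of the whole group.

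\begin{corollary}[Uniform torsion bound]\label{cor:torsion}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Then
\begin{equation}\label{eq:torsion-order}
|E(K)_{\operatorname{tors}}|\ll 2^d(d\log 2d)^3
\end{equation}
with an absolute and effectively computable implied constant. Moreover every prime $p$ dividing $|E(K)_{\operatorname{tors}}|$ satisfies
\begin{equation}\label{eq:torsion-prime}
p\leq\max\left\{(2^{d/2}+1)^2,\ 16\kappa^2d^2\right\}.
\end{equation}
\end{corollary}
For all large $d$ the maximum in \eqref{eq:torsion-prime} is its first term. Reduction modulo $2$ was previously used for small $d$, together with machine computations, by Parent \cite{Parent2} and by Derickx, Kamienny, Stein and Stoll \cite{DKSS}. The corollary is proved in Section \ref{section:torsion}.

\subsection{Notation and conventions}\label{section:notation}
\emph{1.4.1 Groups}: The group $\text{SL}_2(\Z)$ is generated by
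$$S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\qquad\text{and}\qquad\tau=\begin{pmatrix}0&-1\\1&-1\end{pmatrix}.$$
It acts on the right on row vectors, and transitively on $\PN=\mathbb{P}^1(\Z/N\Z)$. On $\PN$ both $S^2$ and $\tau^3$ act trivially. We write $(u:v)$ for the class of a coprime pair $(u,v)\in\Z^2$, and when a single letter denotes such a pair we use it for the class as well. \bigbreak

\noindent \emph{1.4.2 Modular symbols}: For $r,s\in\mathbb{P}^1(\Q)$, the symbol $\{r,s\}\in H(N)$ is the class of the geodesic from $r$ to $s$. The boundary map $\partial$ sends it to the cuspidal divisor $(s)-(r)$, and $\ker\partial=H_1(X_0(N)(\mathbb{C}),\Z)$. For $f\in S_2(\Gamma_0(N))$ we put $\langle\{r,s\},f\rangle=2\pi i\int_r^sf(z)dz$. \bigbreak

\noindent \emph{1.4.3 Hecke operators}: We write $f=\sum_{n\geq1}a_n(f)q^n$ for the expansion at $\infty$. The operator
\begin{equation}\label{def:hecke}
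T_n\{r,s\}=\sum_{\substack{am=n\\(a,N)=1}}\sum_{b=0}^{m-1}\left\{\frac{ar+b}{m},\frac{as+b}{m}\right\}
\end{equation}
is adjoint to the usual $T_n$ on cusp forms. For a prime $\ell\nmid N$ we have $T_nT_\ell=T_{n\ell}+\ell T_{n/\ell}$, where the last term is absent if $\ell\nmid n$. We let $\TT$ be the ring generated by all the $T_n$ acting on $S_2(\Gamma_0(N))$. It also acts on $\ker\partial$. \bigbreak

\noindent \emph{1.4.4 Fields}: For a prime $\pp\mid2$ of a number field $K$, we denote by $K_\pp$ the completion, by $e_\pp$ and $f_\pp$ the ramification index and the residue degree, and by $\mu(K_\pp)$ the group of roots of unity in $K_\pp$. The absolute value on $\overline{\Q}_2$ is written $|\cdot|$. For $0<|q|<1$ we write $\Gm/q^{\Z}$ for the Tate curve with parameter $q$. All implied constants are absolute unless stated otherwise.

\section{Preliminary results}
This section gathers the known results on which the proofs depend. The first two subsections are used for Theorem \ref{thm:symbols}, and the last two for Theorem \ref{thm:hecke} and Corollary \ref{cor:torsion}.

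\subsection{Manin symbols and flows}
If $\begin{psmallmatrix}a&b\\u&v\end{psmallmatrix}\in\text{SL}_2(\Z)$, the \emph{Manin symbol}
\begin{equation}\label{def:manin}
[u:v]=\{b/v,a/u\}
\end{equation}
depends only on $(u:v)\in\PN$. For instance $\we=[0:1]$. We call $\phi:\PN\to\Z$ a \emph{flow} if for every $x\in\PN$
\begin{equation}\label{def:flow}
\phi(x)+\phi(xS)=0\qquad\text{and}\qquad\phi(x)+\phi(x\tau)+\phi(x\tau^2)=0.
\end{equation}

\begin{proposition}[Manin]\label{prop:manin}
For every flow $\phi$ there is a unique homomorphism $H(N)\to\Z$ that sends $[x]$ to $\phi(x)$ for all $x\in\PN$.
\end{proposition}
\begin{proof}
This is Manin's presentation of the homology, see \cite[\S 1]{Manin}. For the relative group see also \cite{Merel} and \cite{Parent1}.
\end{proof}

We denote this homomorphism by $\phi$ as well. Flows are conveniently described by a graph $\mathcal{G}_N$. Its vertices are the $\tau$-orbits in $\PN$, and we write $\langle x\rangle$ for the orbit of $x$. Its directed edges are the elements of $\PN$: the edge $x$ runs from $\langle x\rangle$ to $\langle xS\rangle$, and its reverse is $xS$. A closed walk along the edges $x_1,\dots,x_k$ leaves each vertex as often as it enters it. Hence
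\begin{equation}\label{eq:walk-flow}
\phi=\sum_{i=1}^k(1_{x_i}-1_{x_iS})
\end{equation}
is a flow, where $1_x$ is the indicator function of $x$.

\subsection{Expansion}
\begin{proposition}[Selberg]\label{prop:expansion}
There is an absolute, effectively computable $h>0$ such that for every $N$ and every $U\subseteq\PN$ with $|U|\leq|\PN|/2$,
\begin{equation}
|US\setminus U|+|U\tau\setminus U|\geq h|U|.
\end{equation}
\end{proposition}
\begin{proof}
Selberg's bound $\lambda_1\geq3/16$ \cite{Selberg} implies that the Cayley graphs of the groups $\text{SL}_2(\Z/N\Z)$, with respect to any fixed finite generating set of $\text{SL}_2(\Z)$, form a family of expanders. See \cite[\S\S 4.3 and 4.4]{Lubotzky}. Apply this to the preimage of $U$ under the bottom row map $\text{SL}_2(\Z/N\Z)\to\PN$, whose fibres all have the same size.
\end{proof}

\subsection{Cusp forms of analytic rank zero}
For a newform $g$ of level $M\mid N$, let $S_g$ be the span of the forms $g(kz)$ with $k\mid N/M$. By newform theory $S_2(\Gamma_0(N))=\bigoplus_gS_g$. The summands are the distinct joint eigenspaces of the $T_n$ with $(n,N)=1$, and the eigenvalues are real. By interpolation, the projection $\varepsilon_g$ onto $S_g$ therefore belongs to $\TT\otimes\mathbb{R}$.

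\begin{proposition}\label{prop:duality}
The following maps are isomorphisms:
\begin{enumerate}[itemsep=0em, label=(\arabic*)]
\item $\ker\partial\otimes\mathbb{R}\to\operatorname{Hom}_{\mathbb{C}}(S_2(\Gamma_0(N)),\mathbb{C})$, given by $\gamma\mapsto\langle\gamma,\cdot\rangle$,
\item $S_2(\Gamma_0(N))\to\operatorname{Hom}_{\Z}(\TT,\mathbb{C})$, given by $f\mapsto(t\mapsto a_1(tf))$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first is the period isomorphism of a compact Riemann surface. For the second see \cite[\S 12.4]{DI}.
\end{proof}

\begin{proposition}[Kolyvagin--Logachev, Kato]\label{prop:rank-zero}
There are an abelian variety $A/\Q$ with $A(\Q)$ finite and a morphism $\pi:X_0(N)\to A$ over $\Q$ with $\pi(\infty)=0$ that have the following property. For every $f\in S_{\we}(N)$ with rational Fourier coefficients there is $\omega\in H^0(A,\Omega^1_{A/\Q})$ with $\pi^*\omega=f\,dq/q$.
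\end{proposition}
\begin{proof}
Let $g$ be a newform of level $M\mid N$ with $L(g,1)\neq0$, and let $A_g$ be the associated quotient of $J_0(M)$. The conjugates of $g$ also have non-zero central value \cite{Shimura}, so $A_g(\Q)$ is finite by \cite{KL} or \cite[Corollary 14.3]{Kato}. Take for $A$ the product of one copy of $A_g$ for each conjugacy class of such $g$ and each $k\mid N/M$, and define $\pi$ by the degeneracy maps $z\mapsto kz$. Over $\mathbb{C}$ the image of $\pi^*$ corresponds to $S_{\we}(N)$. The map $\pi^*$ is defined over $\Q$, and so is $f\,dq/q$ by the $q$-expansion principle. Hence $\omega$ can be chosen over $\Q$.
\end{proof}

\subsection{The Tate curve and local torsion}
\begin{proposition}\label{prop:tate}
Let $\mathcal{X}$ be the smooth locus of the standard model of $X_0(N)$ over $\Z_2$. The Tate curve defines a morphism $\iota:\operatorname{Spec}\Z_2[[q]]\to\mathcal{X}$, along which differentials pull back to their $q$-expansions. It sends $q=0$ to the cusp $\infty$, and sends $q\in\overline{\Q}_2$ with $0<|q|<1$ to the point $(\Gm/q^{\Z},\mu_N)$.
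\end{proposition}
\begin{proof}
See \cite[Chapter VII]{DR} or \cite[Chapter 10]{KM}. No condition on the parity of $N$ is needed.
\end{proof}

\begin{lemma}\label{lemma:local}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$, and suppose that there is a prime $\pp\mid2$ at which $E$ does not have split multiplicative reduction. Then $|E(K)_{\operatorname{tors}}|\leq144\cdot2^d$, and every prime factor of this order is at most $(2^{d/2}+1)^2$.
\end{lemma}
\begin{proof}
Consider the usual filtration $E(K_\pp)\supseteq E_0(K_\pp)\supseteq E_1(K_\pp)$. The first quotient has order at most $4$ by \cite[Theorem VII.6.1]{Silverman}. The second is the group of non-singular points of the reduction, so it has order at most $(2^{f_\pp/2}+1)^2\leq3\cdot2^{f_\pp}$. The torsion of $E_1(K_\pp)$ is a $2$-group, and a point of exact order $2^n$ in it forces $2^{n-1}\leq e_\pp$ by \cite[Theorem IV.6.1]{Silverman}. This torsion group thus has order at most $4e_\pp^2$. The statement on prime factors follows, and the total order is at most $48e_\pp^22^{f_\pp}$. To conclude, use $e_\pp^2\leq3\cdot2^{e_\pp-1}$ and $e_\pp+f_\pp-1\leq d$.
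\end{proof}

\section{An overview of the graph approach}
We explain here how the two main arguments work. Nothing in this section is used in the proofs.

\subsection{From independence to connectivity}
Near the vertex $\langle(0:1)\rangle$, the graph $\mathcal{G}_N$ looks like the binary tree of pairs of coprime positive integers. The symbols \eqref{eq:family} only involve the part $\mathcal{B}_D$ of this tree made of pairs with sum at most $D$, together with the edges that leave it. To separate one symbol from the others, we need a closed walk that enters $\mathcal{B}_D$ through a prescribed edge and leaves through a second one. Such walks exist if the complement of $\mathcal{B}_D$ is connected.

Applied directly, expansion shows that the complement has one large component and that the others contain $O(|\mathcal{B}_D|)$ vertices in total. This does not yet say where a given edge leads. The additional observation is that the tree stays embedded in $\mathcal{G}_N$ up to height $\sqrt N$. Every edge leaving $\mathcal{B}_D$ is therefore followed by a long branch that belongs to no other such edge. Consequently \emph{every} component has a boundary that is small compared with its own size, and in an expander only one component can have this property.

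\subsection{From Fourier coefficients to torsion}
By Lemma \ref{lemma:local}, a curve with a very large torsion group is a Tate curve at every prime above $2$. After an isogeny it gives a point of $X_0(N)$, with $N$ large, whose conjugates all lie in the $2$-adic disc around $\infty$. Let $q_1,\dots,q_d$ be their parameters. Each $f\in S_{\we}(N)$ imposes a linear relation on the coefficients of $\log\prod_i(1-q_it)$, as in the method of Chabauty and Coleman \cite{Coleman} on symmetric powers \cite{Siksek}. These relations are incompatible with \eqref{eq:prescribed} for $D=2d$.

The usual difficulty with the prime $2$ is that rational torsion of an abelian variety need not inject into its reduction. It does not arise here, since the logarithm vanishes on all torsion points.

\section{Symbols of small denominator}\label{section:symbols}
In this section we prove Theorems \ref{thm:symbols} and \ref{thm:hecke}. With $h$ as in Proposition \ref{prop:expansion}, we fix an integer $\kappa\geq2$ such that
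\begin{equation}\label{def:kappa}
3(\kappa-1)h>1.
\end{equation}

\subsection{The tree of positive pairs}
For $(u,v)\in\mathbb{R}^2$ put $\|(u,v)\|=\max\{|u|,|v|,|u+v|\}$. This norm is invariant under $\tau$. Its unit ball is the hexagon with vertices $\pm(1,0)$, $\pm(0,1)$, $\pm(1,-1)$. Any two of these have determinant $0$ or $\pm1$, so by convexity
\begin{equation}\label{eq:determinant}
|\det(w,w')|\leq\|w\|\,\|w'\|.
\end{equation}

A \emph{node} is a pair $w=(u,v)$ of coprime positive integers, so that $\|w\|=u+v$. Its \emph{children} are $w^+=(u+v,v)$ and $w^-=(u,u+v)$. By the Euclidean algorithm the nodes form a binary tree with root $(1,1)$, and the parent of any other node $(u,v)$ has norm $\max\{u,v\}$. A direct computation gives
\begin{equation}\label{eq:children}
w^+S=w\tau\qquad\text{and}\qquad w^-S=-w\tau^2.
\end{equation}
Thus in $\mathcal{G}_N$ the edges $w^+$ and $w^-$ end at $\langle w\rangle$, and the edges that start at $\langle w\rangle$ are $w$, $w^+S$ and $w^-S$. The edge $(1:1)$ ends at the vertex
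$$o=\{(1:-1),(1:0),(0:1)\},$$
and the edges $(0:1)$ and $(1:0)$ are the two directions of a loop at $o$.

\begin{lemma}\label{lemma:embedding}
As $w$ ranges over the nodes with $\|w\|<\sqrt N$, the vertices $\langle w\rangle$ are distinct from each other and from $o$, and each of them has three elements.
\end{lemma}
\begin{proof}
Two coprime pairs with the same class in $\PN$ have determinant divisible by $N$. If both have norm less than $\sqrt N$, the determinant vanishes by \eqref{eq:determinant}, so the pairs agree up to sign. It therefore suffices to check the assertions in $\Z^2/\{\pm1\}$. There $\tau$ has no fixed coprime pair. For a node $w=(u,v)$, each of $w\tau=(v,-u-v)$ and $w\tau^2=(-u-v,u)$ has coordinates of opposite signs, so $w$ is the only node in its orbit. Finally the pairs defining $o$ have norm $1$, and nodes have norm at least $2$.
\end{proof}

\subsection{Connectivity of the complement}
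For $D\geq1$ we define
$$\mathcal{B}_D=\{o\}\cup\{\langle w\rangle: w\text{ a node with }\|w\|\leq D\}.$$
We call a node $(u,v)$ an \emph{exit} if $\max\{u,v\}\leq D<u+v$. Exits are the nodes at which a descending path from the root first has norm greater than $D$. In particular no exit descends from another one.

\begin{proposition}\label{prop:connected}
If $N>\kappa^2D^2$, the graph obtained from $\mathcal{G}_N$ by deleting the vertices in $\mathcal{B}_D$ is connected.
\end{proposition}
\begin{proof}
Let $\mathcal{C}$ be a connected component, and let $U\subseteq\PN$ be the union of the orbits that are vertices of $\mathcal{C}$. Then $U$ is non-empty and $U\tau=U$. Let $k$ be the number of exits $w$ with $\langle w\rangle\in\mathcal{C}$.

We first bound the boundary of $U$. Suppose that $x\in U$ and $xS\notin U$. Since $\mathcal{C}$ is a component, the edge $xS$ starts in $\mathcal{B}_D$, and it ends outside $\mathcal{B}_D$. By \eqref{eq:children}, the edges starting in $\mathcal{B}_D$ are the two directions of the loop at $o$, the nodes $w$ with $\|w\|\leq D$, and the edges $wS$ where $w$ is a node with $\|w\|\leq D$ or an exit. All of these end in $\mathcal{B}_D$, except for the edges $wS$ with $w$ an exit. So $x$ is the class of an exit, and
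\begin{equation}\label{eq:boundary}
|US\setminus U|+|U\tau\setminus U|\leq k.
\end{equation}

We next bound $|U|$ from below. For each of the $k$ exits $(u,v)$, consider the chain of nodes
$$(u,v+ju)\qquad(0\leq j\leq\kappa-2),$$
in which each is a child of the one before. Their norms lie in $(D,\kappa D]$, and $\kappa D<\sqrt N$. Chains that start at different exits are disjoint. By Lemma \ref{lemma:embedding}, these $(\kappa-1)k$ nodes give distinct vertices outside $\mathcal{B}_D$, with three elements each. Each chain is a path that starts in $\mathcal{C}$ and avoids $\mathcal{B}_D$, so it stays in $\mathcal{C}$. Hence
\begin{equation}\label{eq:volume}
|U|\geq3(\kappa-1)k.
\end{equation}

By \eqref{def:kappa} and \eqref{eq:volume} we have $k<h|U|$. In view of \eqref{eq:boundary}, Proposition \ref{prop:expansion} forces $|U|>|\PN|/2$. Different components give disjoint sets $U$, so there is only one.
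\end{proof}

\subsection{Proof of Theorems \ref{thm:symbols} and \ref{thm:hecke}}
A family $\gamma_1,\dots,\gamma_k$ in $H(N)$ is primitive if and only if there are homomorphisms $\phi_i:H(N)\to\Z$ for which the matrix $(\phi_i(\gamma_j))$ is invertible over $\Z$. In that case the $\phi_i$ may be chosen so that the matrix is the identity.

\begin{proof}[Proof of Theorem \ref{thm:symbols}]
\emph{4.3.1 Independence}: Suppose that $N>\kappa^2D^2$. Let $0=r_0<r_1<\dots<r_M=1$ be the Farey sequence of order $D$, so that $\mathcal{F}_D=\{r_0,\dots,r_{M-1}\}$. For $1\leq i\leq M$ write $r_{i-1}=b/v$ and $r_i=a/u$ in lowest terms, and put $w_i=(u,v)$. By the basic properties of Farey sequences $av-bu=1$, and $w_1,\dots,w_M$ are the exits, each listed once. By \eqref{def:manin} we have $[w_i]=\{r_{i-1},r_i\}$, and hence
\begin{equation}\label{eq:telescope}
\{r_k,\infty\}=[0:1]-\sum_{i=1}^k[w_i]\qquad(0\leq k<M).
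\end{equation}
By Lemma \ref{lemma:embedding}, the edges $w_i$ start at distinct vertices outside $\mathcal{B}_D$. They all end in $\mathcal{B}_D$.

Let $\phi_0$ be the flow \eqref{eq:walk-flow} of the loop $(0:1)$. As $N>1$ we have $(0:1)\neq(1:0)$, so $\phi_0(0:1)=1$. Also $\phi_0(w_i)=0$ for every $i$. By \eqref{eq:telescope}, $\phi_0$ takes the value $1$ on every $\{r_k,\infty\}$.

Now let $1\leq j<M$, which requires $D\geq2$. The path in the tree from $w_{j+1}$ to $w_j$ has all its interior nodes of norm at most $D$. It gives a walk in $\mathcal{G}_N$ that begins with the edge $w_{j+1}$, ends with the edge $w_jS$, and has all its interior vertices in $\mathcal{B}_D\setminus\{o\}$. By Proposition \ref{prop:connected} we can close it by a walk from $\langle w_j\rangle$ to $\langle w_{j+1}\rangle$ that avoids $\mathcal{B}_D$. Let $\phi_j$ be the flow of the closed walk. This walk never visits $o$, and it passes between $\mathcal{B}_D$ and the complement only along $w_{j+1}$ and $w_jS$. Therefore
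$$\phi_j(0:1)=0,\qquad\phi_j(w_j)=-1,\qquad\phi_j(w_{j+1})=1,\qquad\phi_j(w_i)=0\quad(i\neq j,j+1).$$
By \eqref{eq:telescope}, $\phi_j(\{r_k,\infty\})$ is $1$ for $k=j$ and $0$ otherwise. The matrix $(\phi_j(\{r_k,\infty\}))_{0\leq j,k<M}$ is thus unitriangular, and the family \eqref{eq:family} is primitive. \bigbreak

\noindent \emph{4.3.2 Dependence}: Suppose that $D\geq4\sqrt N$. By Bertrand's postulate there are two primes in $(\sqrt N,4\sqrt N]$. Their product exceeds $N$, so one of them, say $s$, does not divide $N$. Put $m=\lfloor N/s\rfloor+1$ and $u=ms-N$. Then $1\leq m\leq s$ and $1\leq u<s$, and $(u:s)=(ms:s)=(m:1)$ in $\PN$. Choose integers $a,b$ with $as-bu=1$. The equality $[u:s]=[m:1]$ reads
\begin{equation}
\{b/s,\infty\}+\{1/m,\infty\}-\{a/u,\infty\}-\{0,\infty\}=0.
\end{equation}
All four denominators are at most $s\leq D$. The first fraction has denominator exactly $s$, while the two with a minus sign have smaller denominators. After reducing the fractions modulo $1$, we therefore have a non-trivial relation in the family \eqref{eq:family}.
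\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
By \eqref{def:hecke},
$$T_n\we=\sum_{\substack{am=n\\(a,N)=1}}\sum_{b=0}^{m-1}\{b/m,\infty\}.$$
This involves only fractions of denominator at most $n$, and each fraction in $[0,1)$ of denominator exactly $n$ occurs once. Suppose that $N>\kappa^2D^2$, and for each $j\leq D$ choose an element of $\mathcal{F}_D$ of denominator $j$. By Theorem \ref{thm:symbols} there is a homomorphism $H(N)\to\Z$ equal to $1$ on its symbol and to $0$ on the other symbols \eqref{eq:family}. This homomorphism is $1$ on $T_j\we$ and $0$ on $T_n\we$ for $n<j$, which proves (1). \bigbreak

For (2) put $\ell=\ell_N$ and $\we'=(T_\ell-\ell-1)\we$. The cusps $b/\ell$ are all $\Gamma_0(N)$-equivalent to $0$, so $\partial T_\ell\we=(\ell+1)\partial\we$ and $\we'\in\ker\partial$. By (1) the family $T_1\we,\dots,T_{\ell D}\we$ is primitive. For $n\leq D$, the element $T_n\we'$ is the sum of $T_{n\ell}\we$ and an integer combination of the $T_m\we$ with $m<n\ell$. So $T_1\we',\dots,T_D\we'$ is primitive as well, and there are homomorphisms $\psi_j:H(N)\to\Z$ with
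$$\psi_j(T_n\we')=\delta_{j=n}\qquad(1\leq j,n\leq D).$$
By Proposition \ref{prop:duality} (2) there is a cusp form $f_j$ such that
\begin{equation}\label{eq:def-fj}
a_1(tf_j)=\psi_j(t\we')
\end{equation}
for all $t\in\TT$, and hence by linearity for all $t\in\TT\otimes\mathbb{R}$. Its coefficients $a_n(f_j)=\psi_j(T_n\we')$ are integers, and \eqref{eq:prescribed} holds.

It remains to show that $f_j\in S_{\we}(N)$. Let $g$ be a newform of level dividing $N$ with $L(g,1)=0$. Since $\langle\we,g(kz)\rangle=-L(g,1)/k$, the element $\we$ pairs trivially with $S_g$. For every cusp form $f$ we then have
$$\langle\varepsilon_g\we',f\rangle=\langle\we,\varepsilon_g(T_\ell-\ell-1)f\rangle=0,$$
so $\varepsilon_g\we'=0$ by Proposition \ref{prop:duality} (1). Taking $t=T_n\varepsilon_g$ in \eqref{eq:def-fj} gives $a_n(\varepsilon_gf_j)=0$ for all $n$. Thus $f_j$ has no component in $S_g$.
\end{proof}

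\section{The torsion bound}\label{section:torsion}
We now prove Corollary \ref{cor:torsion}. Throughout, $K$ is a number field of degree $d$ and $\sigma$ ranges over the $d$ embeddings $K\to\overline{\Q}_2$. We say that $x\in X_0(N)(K)$ is \emph{close to $\infty$} if for every $\sigma$ there is $q_\sigma\in\overline{\Q}_2$ with $0<|q_\sigma|<1$ such that
$$\sigma(x)=(\Gm/q_\sigma^{\Z},\mu_N).$$
For such a point we put $s_n=\sum_\sigma q_\sigma^n$.

\subsection{Points close to the cusp}
\begin{lemma}\label{lemma:log}
Let $x\in X_0(N)(K)$ be close to $\infty$, and let $f\in S_{\we}(N)$ have integer Fourier coefficients. Then
\begin{equation}
\sum_{n\geq1}a_n(f)\frac{s_n}{n}=0.
\end{equation}
\end{lemma}
\begin{proof}
Take $A$, $\pi$ and $\omega$ from Proposition \ref{prop:rank-zero}. Let $\mathcal{A}$ be the N\'eron model of $A$ over $\Z_2$, and let $z=(z_1,\dots,z_r)$ be formal coordinates along its zero section. Let $\lambda\in\Q_2[[z]]$ be the formal logarithm with $d\lambda=\omega$ and $\lambda(0)=0$. The partial derivatives of $\lambda$ have bounded coefficients, so its coefficients of degree $k$ have absolute value $O_\omega(k)$. Hence $\lambda$ converges on the subgroup
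$$A_1=\{z:|z_1|,\dots,|z_r|<1\}\subseteq A(\overline{\Q}_2),$$
and defines a homomorphism $A_1\to\overline{\Q}_2$.

By the N\'eron mapping property, $\pi$ extends to a morphism $\mathcal{X}\to\mathcal{A}$. By Proposition \ref{prop:tate} and the equality $\pi(\infty)=0$, the composite $\pi\circ\iota$ is given by power series $z_i(q)\in q\Z_2[[q]]$. The series $\lambda(z(q))$ has no constant term and has differential $f\,dq/q$, so it equals $\sum_na_n(f)q^n/n$. Since the $z_i(q)$ have integral coefficients, this identity may be evaluated at any $q$ with $|q|<1$. We obtain $\pi(\sigma(x))\in A_1$ and
$$\lambda\Big(\sum_\sigma\pi(\sigma(x))\Big)=\sum_{n\geq1}a_n(f)\frac{s_n}{n}.$$
The point $\sum_\sigma\pi(\sigma(x))$ is the trace of $\pi(x)$ from $K$ to $\Q$. It lies in the finite group $A(\Q)$, so the left hand side vanishes.
\end{proof}

\begin{proposition}\label{prop:close}
If $X_0(N)(K)$ contains a point close to $\infty$, then $N\leq4\kappa^2\ell_N^2d^2$. In particular $N\ll(d\log2d)^2$.
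\end{proposition}
\begin{proof}
Consider the polynomial $Q(t)=\prod_\sigma(1-q_\sigma t)$, of degree exactly $d$. The parameter $q_\sigma$ is the value at $1/\sigma(j(x))$ of a fixed power series with integer coefficients. So the $q_\sigma$ are permuted by $\text{Gal}(\overline{\Q}_2/\Q_2)$, and since $|q_\sigma|<1$ we have $Q\in1+2t\Z_2[t]$. On squaring we may write
$$Q^2=1+2^mR,$$
where $m\geq2$ and $R\in t\Z_2[t]$ has degree at most $2d$ and is non-zero modulo $2$. For $k\geq2$ the number $2^{mk}/k$ is divisible by $2^{m+1}$ in $\Z_2$. Hence, coefficient by coefficient,
\begin{equation}
-2\sum_{n\geq1}\frac{s_n}{n}t^n=\log(1+2^mR)\equiv2^mR\pmod{2^{m+1}}.
\end{equation}
The numbers $b_n=-2^{1-m}s_n/n$ therefore lie in $\Z_2$. They are even for $n>2d$, and $b_j$ is odd for some $j\leq2d$.

Suppose that $N>4\kappa^2\ell_N^2d^2$, and let $f_j$ be the form given by Theorem \ref{thm:hecke} (2) with $D=2d$. Lemma \ref{lemma:log} gives
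$$0=b_j+\sum_{n>2d}a_n(f_j)b_n\equiv1\pmod2,$$
which is absurd. This proves the first assertion. The second follows because $\ell_N\ll\log2N$ by Chebyshev's estimates.
\end{proof}

\subsection{The split multiplicative case}
Let $W$ be the least common multiple of the numbers $|\mu(K_\pp)|$ for $\pp\mid2$. We have $|\mu(K_\pp)|=2^{a_\pp}(2^{f_\pp}-1)$ with $2^{a_\pp}\leq2e_\pp\leq2^{e_\pp}$. Since $\max_\pp e_\pp+\sum_\pp f_\pp\leq d+1$, it follows that
\begin{equation}\label{eq:roots-of-unity}
W\leq2^{d+1}.
\end{equation}

\begin{lemma}\label{lemma:isogeny}
Suppose that $E/K$ has split multiplicative reduction at every $\pp\mid2$, and that $E(K)$ has a point of order $n$. Put $N=n/\gcd(n,W)$. Then $X_0(N)(K)$ contains a point close to $\infty$.
\end{lemma}
\begin{proof}
Let $C\subseteq E(K)$ be cyclic of order $n$, and let $C_0$ be its subgroup of order $\gcd(n,W)$. The isogeny $E/C_0\to E/C$ is cyclic of degree $N$ and defined over $K$. Let $C'$ be the kernel of its dual. We claim that $x=(E/C,C')\in X_0(N)(K)$ is close to $\infty$.

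Fix an embedding $\sigma$, and identify the corresponding completion $K_\pp$ with a subfield of $\overline{\Q}_2$. By Tate's uniformisation $E\simeq\Gm/q^{\Z}$ over $K_\pp$. Let $\widetilde{C}_0\subseteq\widetilde{C}\subseteq K_\pp^\times$ be the preimages of $C_0$ and $C$. The group of units in $\widetilde{C}$ injects into $C$. It is therefore equal to $\mu_t$ for some $t$ that divides both $n$ and $|\mu(K_\pp)|$. Then $t$ divides $|C_0|$, and as $C$ is cyclic we get $\mu_t\subseteq\widetilde{C}_0$.

The quotient $\widetilde{C}/\mu_t$ is a non-trivial subgroup of the value group of $K_\pp$, so it is infinite cyclic. Hence $z\mapsto z^t$ maps $\widetilde{C}$ onto $q_\sigma^{\Z}$ for some $q_\sigma$ with $0<|q_\sigma|<1$. It maps $\widetilde{C}_0$, which has index $N$ and contains $\mu_t$, onto $q_\sigma^{N\Z}$. This identifies $E/C_0\to E/C$ with the natural projection
$$\Gm/q_\sigma^{N\Z}\longrightarrow\Gm/q_\sigma^{\Z}.$$
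The dual isogeny is induced by $z\mapsto z^N$ and has kernel $\mu_N$. So $\sigma(x)=(\Gm/q_\sigma^{\Z},\mu_N)$, as claimed.
\end{proof}

\subsection{Proof of Corollary \ref{cor:torsion}}
\begin{proof}[Proof of Corollary \ref{cor:torsion}]
By Lemma \ref{lemma:local} we may assume that $E$ has split multiplicative reduction at every prime above $2$. Write
$$E(K)_{\text{tors}}\simeq\Z/n_0\Z\times\Z/n\Z\qquad\text{with }n_0\mid n.$$
Lemma \ref{lemma:isogeny}, Proposition \ref{prop:close} and \eqref{eq:roots-of-unity} give
\begin{equation}
n\leq W\cdot\frac{n}{\gcd(n,W)}\ll2^d(d\log2d)^2.
\end{equation}
By the Weil pairing $K$ contains the $n_0$-th roots of unity, so $\varphi(n_0)\leq d$ and $n_0\ll d\log2d$. This proves \eqref{eq:torsion-order}.

The bound \eqref{eq:torsion-prime} is clear for $p=2$, so let $p$ be an odd prime dividing $n$. If $p\mid W$, then $p$ divides some $2^{f_\pp}-1$, and so $p<2^d$. Otherwise we apply Lemma \ref{lemma:isogeny} to a point of order $p$, and find a point of $X_0(p)(K)$ close to $\infty$. Since $\ell_p=2$, Proposition \ref{prop:close} gives $p\leq16\kappa^2d^2$.
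\end{proof}

\pagebreak
\end{document}
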